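\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Secure Broadcasting Using Short Keys\\ and a Random Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A transmitter wishes to send a confidential bit to an arbitrary group among $n$ receivers, while the other receivers may collude. If the receivers hold independent secret keys, every member of the group has to be served separately. This paper asks whether correlated keys and an ideal hash function can remove this cost, and shows that for short keys they cannot. The hash function is a random oracle. Key generation and encoding may use it without restriction, and each decoder makes at most $q$ queries. If the key length and the group size $g$ are below $n^{1/8}/\mathrm{polylog}(nq)$, then a code that broadcasts fewer than a constant times $g/\log^4(nq)$ bits is broken with $O(n^2q^2)$ queries. Serving the members one at a time is therefore optimal up to a polylogarithmic factor. It follows that broadcast encryption with short keys and short ciphertexts has no fully black-box construction from one-way functions, even if a public key of linear length is allowed. The bound extends to reversely degraded broadcast channels. Finally, it is shown that hashing shortens the keys of a pairwise key predistribution scheme by at most a factor $O(\log^2(nq))$.
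\end{abstract}

\section{Introduction}

Shannon's one-time pad \cite{Shannon} secures a transmission to one receiver without increasing its length. With several receivers this is no longer so. Schaefer, Khisti, and Poor \cite{SKP} studied a common message for two receivers that hold independent keys. They observed that a key which helps one receiver interferes with the other, and proved that for equal channel outputs nothing is better than time-sharing. They left open what happens for many receivers and for keys of limited size.

With many receivers, the intended group usually changes from one transmission to the next, and the excluded receivers become the eavesdropper. This is the problem of \emph{broadcast encryption}, formulated by Fiat and Naor \cite{FiatNaor}. Trade-offs between key length and transmission length were studied in \cite{BMS,LubyStaddon}, and more recently as secure groupcast in \cite{Sun}. Practical schemes have two resources that are absent from \cite{SKP}. The keys are correlated by design, and a hash function expands each short key into much more key material. Hash-based schemes such as those of Naor, Naor, and Lotspiech \cite{NNL} are efficient when few receivers are excluded. For an arbitrary group, however, they still send a number of bits that is nearly linear in its size.

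Algebraic assumptions do remove this cost. Boneh, Gentry, and Waters \cite{BGW} used pairings to obtain keys and ciphertexts with a constant number of group elements, together with a public key of linear length. Agrawal and Yamada \cite{AY} made all three short. This raises a basic question: \emph{can short keys and short ciphertexts be obtained from a hash function alone?}

Known lower bounds do not answer it. Those of Luby and Staddon \cite{LubyStaddon} and of Austrin and Kreitz \cite{AK} concern combinatorial schemes, in which the message is encrypted under keys of subsets of receivers. Katz and Yerukhimovich \cite{KY} separated certain forms of public-key broadcast encryption from trapdoor permutations. There the attacker can run the encoder, which is impossible in our secret-key setting. Closest in spirit is the work of Tang and Zhang \cite{TZ} on the related problem of traitor tracing. They proved a lower bound in the random oracle model, assuming that the keys are generated without access to the oracle.

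We answer the question in the negative and make no such assumption. The key generator and the encoder may depend on the entire oracle. The decoders may be adaptive and may err, and their number of queries enters the bound only through its logarithm. The conclusion is that of \cite{SKP}, up to a polylogarithmic factor: time-sharing is optimal.

The proof has three ingredients. The first is an inequality that bounds how much a public process can learn about a party's oracle answers, other than by reading them. It is related to Shearer's inequality \cite{CGFS,GLSS}, and it is proved by polynomial extrapolation in the tradition of \cite{LinialNisan,NisanSzegedy}. The second is a stage of corruptions after which two disjoint groups rarely share an unknown oracle point. It uses the heavy-query learning of Impagliazzo and Rudich \cite{IR,BM} and a chain-rule averaging argument as in correlation rounding \cite{RT}. The third is a schedule of transmissions, taken from a finite geometry, that spreads the information in each ciphertext over many receivers.

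Section~\ref{sec:independent} recalls the case of independent keys, and Section~\ref{sec:model} introduces the model. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}. Section~\ref{sec:conclusion} concludes the paper.

\subsection*{Notation}

We write $[n]=\{1,\dots,n\}$. The symbol $\log$ denotes the binary logarithm, and entropies are in bits. Relative entropy $D(\cdot\|\cdot)$ is measured in nats, and $\mathrm{TV}$ is the total variation distance. All constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\section{Broadcasting with Independent Secret Keys}
\label{sec:independent}

Suppose that two receivers hold independent keys and see the same channel output $Y$ as the eavesdropper. By \cite[Theorem~2]{SKP}, the secrecy capacity is $\frac12\max_{P_X}I(X;Y)$.

The reason is easy to see for a noiseless channel and any group $\cS$. Let $C$ be the broadcast, and let the message $M$ and the keys $K_i$ be independent. Perfect secrecy and correct decoding give $I(K_i;C|M)\geq H(M)$ for each $i\in\cS$. Hence
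\begin{equation}
H(C)\geq\sum_{i\in\cS}I(K_i;C|M)\geq|\cS|\,H(M).
\label{eq:independent}
\end{equation}

Correlated keys invalidate the first inequality. If there is a separate key for every group, a single bit of broadcast suffices for a one-bit message, but the keys are very long. A hash function appears to avoid this price, since its values are an unlimited supply of key material. The key generator can also tie these values to the keys. For instance, it may give receiver $i$ a private seed, together with the sum of a common secret and the hash of that seed. The common secret is then invisible in the joint distribution of the keys alone. A converse has to cover all such arrangements.

\section{Broadcasting with a Random Oracle}
\label{sec:model}

The hash function is a uniformly random map $\cO:\cX\to\{-1,+1\}$ on a finite set $\cX$ of \emph{points}. A function with longer outputs is read one bit at a time. It is convenient to consider groups of even size $2s$, with $s\geq2$.

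\begin{definition}
\label{def:code}
An $(n,s,\kappa,\beta,q)$-\emph{code} consists of the following.
\begin{itemize}
\item A key generator, which is an arbitrary stochastic map from $\cO$ to a master key $K_0$, a public string $A\in\{0,1\}^{n\kappa}$, and keys $K_1,\dots,K_n\in\{0,1\}^\kappa$.
\item An encoder, which is an arbitrary stochastic map from $(\cO,K_0,\cS,M)$ to a ciphertext $C\in\{0,1\}^\beta$. Here $\cS\subset[n]$ has size $2s$ and $M$ is a uniform bit.
\item Decoders $\varphi_i^{\cO}(A,K_i,\cS,C)\in\{0,1\}$, $i\in\cS$, each making at most $q\geq1$ adaptive queries to $\cO$.
\end{itemize}
The code has \emph{error} $\eta$ if $\Pr\{\varphi_i^{\cO}(A,K_i,\cS,C)\neq M\}\leq\eta$ for all $\cS$ and $i\in\cS$. The probability is over the oracle, the keys, the message, and the encoder.
\end{definition}

We take the decoders to be deterministic. This loses nothing, since for each pair $(i,\cS)$ the coins of a randomized decoder can be fixed to their best value.

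\begin{definition}
\label{def:attack}
An \emph{attack} selects in advance, possibly at random, a coalition $\cT\subset[n]$, a list of groups, and a challenge group disjoint from $\cT$. An independent uniform bit is encoded for each of these groups. The coalition receives $A$, the keys $(K_i)_{i\in\cT}$, and the ciphertexts. It then queries $\cO$ and \emph{succeeds} if it guesses the bit sent to the challenge group.
\end{definition}

As usual in this model \cite{IR}, only the queries of the coalition are counted, and its computation is free. The coalition is given no plaintexts and makes no adaptive corruptions. A successful attack therefore violates the standard security notions for broadcast encryption.

\section{Main Results}
\label{sec:results}

Throughout, $\ell=\log(nq)$.

\subsection{Noiseless Channels}

\begin{theorem}
\label{thm:main}
There is an absolute constant $c$ with the following property. Consider an $(n,s,\kappa,\beta,q)$-code with error $\eta$ such that
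\begin{equation}
n\geq c\,(\kappa+s+\log n)^8\,\ell^{22}
\label{eq:short}
\end{equation}
and
\begin{equation}
\beta\leq\frac{s}{c\,\ell^4}.
\label{eq:beta}
\end{equation}
Then there is an attack that makes at most $cn^2q^2$ queries and succeeds with probability at least $0.9-3\eta$.
\end{theorem}
\begin{IEEEproof}
The coalition corrupts receivers in rounds, until it can imitate a member of the challenge group whose key it does not hold. The details are in Section~\ref{sec:proofmain}.
\end{IEEEproof}

\begin{remark}
The theorem is tight up to the factor $\ell^4$. Give the receivers independent keys of $\lambda$ bits. Broadcast a random string $\rho$ of $\lambda$ bits and, for each $i\in\cS$, the message masked by $\cO(K_i,\rho)$. This time-sharing code has $\beta=2s+\lambda$ and $q=1$.
\end{remark}

\begin{remark}
Some limit on the key length is necessary, as the example in Section~\ref{sec:independent} shows. We do not claim that the exponent $8$ in \eqref{eq:short} is optimal. In particular, the theorem leaves open the case in which the keys, or the public string per receiver, are longer than $n^{1/8}$.
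\end{remark}

The next statement uses the notion of a fully black-box construction from \cite{RTV}. We write $\lambda$ for the security parameter.

\begin{corollary}
\label{cor:blackbox}
Fix $\gamma>0$. There is no fully black-box construction from one-way functions of a collusion-resistant broadcast encryption scheme for arbitrary groups that has error at most $0.1$, keys and ciphertexts of $n^{1/8-\gamma}\,\mathrm{poly}(\lambda)$ bits, and a public key of $n\cdot\mathrm{poly}(\lambda)$ bits.
\end{corollary}
\begin{IEEEproof}
Instantiate the construction with a random function, so that $q\leq\mathrm{poly}(n,\lambda)$. Take $s=\lceil c\ell^4\beta\rceil$, and let $n$ be a sufficiently large fixed power of $\lambda$. Then \eqref{eq:short} and \eqref{eq:beta} hold for large $\lambda$. Hence an attack with polynomially many queries succeeds with probability at least $0.6$.

For a set of functions of positive measure, this attack has constant advantage for infinitely many $\lambda$. The reduction would invert these functions with polynomially many queries. But with probability one, a random function is one-way against a given algorithm that makes polynomially many queries \cite{IR}.
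\end{IEEEproof}

Thus the parameters of \cite{BGW} cannot be reached by black-box use of one-way functions.

\subsection{Strongest Eavesdropper}

Now let the encoder produce $N_c$ inputs to a discrete memoryless broadcast channel. Assume, as in the reversely degraded case of \cite{SKP}, that $X-Z-Y_i$ is a Markov chain for every $i$. Receiver $i$ decodes from $Y_i^{N_c}$, and the coalition observes $Z^{N_c}$. Let $\mathcal{Z}$ be the alphabet of $Z$.

\begin{corollary}
If \eqref{eq:short} holds and $\lceil N_c\log|\mathcal{Z}|\rceil\leq s/(c\ell^4)$, then the conclusion of Theorem~\ref{thm:main} holds for this channel.
\end{corollary}
\begin{IEEEproof}
Regard $Z^{N_c}$ as the ciphertext. A randomized decoder can simulate $Y_i^{N_c}$ from it, so we obtain a code in the sense of Definition~\ref{def:code} with the same error.
\end{IEEEproof}

\subsection{Pairwise Keys}

In key predistribution \cite{Blom,BDHKVY} there is no broadcast. The key generator is as in Definition~\ref{def:code}. For each $j\neq i$, receiver $i$ computes a bit $\psi_i^{\cO}(A,K_i,j)$ with at most $q$ queries. The scheme has error $\eta$ if, for every pair, the bits computed by its two members differ with probability at most $\eta$.

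Without an oracle, perfect security against a constant fraction of the receivers requires keys of length linear in $n$ \cite{Blom,BDHKVY}. The oracle changes this very little.

\begin{theorem}
\label{thm:pairwise}
There is an absolute constant $c$ with the following property. If $\kappa+\log n\leq n/(c\ell^2)$, then there are a random coalition $\cT$ with $|\cT|\leq2n/3$ and a random pair $i,j\notin\cT$ such that the coalition guesses $\psi_j^{\cO}(A,K_j,i)$ with probability at least $0.9-\eta$. It uses $A$, its own keys, and at most $cn^4q^2$ queries.
\end{theorem}
\begin{IEEEproof}
After enough corruptions, the views of two further receivers are nearly independent. See Section~\ref{sec:proofpairwise}.
\end{IEEEproof}

Storing one independent bit for each pair gives $\kappa=n-1$. So the bound is tight up to the factor $\ell^2$.

\section{Proofs}
\label{sec:proofs}

\subsection{Sessions}

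A \emph{session} is a finite sequence of random variables $Y_1,Y_2,\dots$, jointly distributed with $\cO$. Each step has one of two types, fixed in advance.
\begin{itemize}
\item A \emph{message} is a binary string of fixed length. It may depend on $\cO$ and on anything else.
\item A \emph{query} is $Y_t=\cO(X_t)$, where the point $X_t$ is a function of the earlier steps. Depending on the earlier steps, a query may also be idle. It then involves no point and returns $+1$.
\end{itemize}
A query is \emph{new} if it is not idle and its point has not been queried earlier in the session. The \emph{budget} of a session is the total length of its messages. Under its \emph{uniform law}, messages and answers to new queries are drawn uniformly, and repeated queries receive the earlier answer.

\begin{lemma}
\label{lem:budget}
Let a session have law $P$, uniform law $U$, and budget at most $B$. Put $\mu_t=\E[Y_t|Y_1,\dots,Y_{t-1}]$ if step $t$ is a new query, and $\mu_t=0$ otherwise. Then $D(P\|U)\leq B$ and $\E\sum_t\mu_t^2\leq2B$.
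\end{lemma}
\begin{IEEEproof}
An outcome with $r$ new queries fixes $\cO$ at $r$ points. Its probability is therefore at most $2^{-r}$ under $P$, and at least $2^{-r-B}$ under $U$. This gives the first claim. The relative entropy of a sign with mean $\mu$ from a fair sign lies between $\mu^2/2$ and $\mu^2$. The second claim now follows from the chain rule.
\end{IEEEproof}

The next lemma is the heavy-query procedure of \cite{IR,BM}.

\begin{lemma}
\label{lem:heavy}
Let $\cD\subset\cX$ be any random set with $|\cD|\leq d$, and let $\epsilon>0$. Every session can be extended by queries, at most $d/\epsilon$ of them non-idle in expectation, with the following result. Given the extended session, each point not yet queried lies in $\cD$ with probability at most $\epsilon$.
\end{lemma}
\begin{IEEEproof}
As long as some unqueried point has conditional probability greater than $\epsilon$, query the first such point. Pad with idle queries to length $|\cX|$. Each non-idle query falls in $\cD$ with conditional probability greater than $\epsilon$, and at most $d$ of them do.
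\end{IEEEproof}

\subsection{An Inequality for Sessions with Agents}

Consider a \emph{public} session and $N$ \emph{agents}. Each agent has \emph{private} messages and queries, inserted at fixed positions among the public steps. The point of a public query depends only on earlier public steps. The point of a private query depends only on earlier public steps and earlier steps of the same agent.

For $\cI\subset[N]$, let $\Sigma_\cI$ be the session formed by the public steps and the steps of the agents in $\cI$. Let $B$ bound the budget of $\Sigma_{[N]}$. Write $P_a$ and $U_a$ for the law and the uniform law of $\Sigma_{\{a\}}$, and $P_\emptyset$ and $U_\emptyset$ for those of the public session.

We say that the \emph{multiplicity} is at most $k$, where $k\geq1$, if the following holds in every outcome. For each point $x$, at most $k$ agents $a$ make a private query at $x$ that is new in $\Sigma_{\{a\}}$.

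Define a law $Q_a$ for $\Sigma_{\{a\}}$ step by step.
\begin{itemize}
\item Private steps are generated as under $U_a$.
\item A public query at a point already queried in $\Sigma_{\{a\}}$ receives the earlier answer.
\item Every other public step is drawn from its true conditional law given the earlier \emph{public} steps. If that law is undefined, any law may be used.
\end{itemize}
Under $Q_a$, the agent influences the public steps only through points that both of them query.

\begin{lemma}
\label{lem:main}
If the multiplicity is at most $k$, then
\begin{equation}
\sum_{a=1}^ND(P_a\|Q_a)\leq12k^2B.
\end{equation}
\end{lemma}

The important feature is that the number of queries does not appear.

\begin{IEEEproof}
We use two classical inequalities for a real polynomial $f$ of degree at most $r$ \cite[Ch.~5]{BE}. Markov's inequality gives $|f'(0)|\leq2r^2\max_{[0,1]}|f|$. Bernstein's inequality gives $|f'(0)|\leq r\max_{[-1,1]}|f|$.

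Let $t$ range over the queries that are new in the public session. Let $\mu_t$ be the mean of $Y_t$ given the earlier public steps. Let $m_t\leq k$ be the number of agents that queried $X_t$ before step $t$.

The ratio $P_\emptyset/U_\emptyset$ is a product over the public steps, in which such a step $t$ contributes $1+\mu_tY_t$. The ratio $Q_a/U_a$ is the same product, without the factors of those $t$ for which agent $a$ queried $X_t$ first. Therefore
\begin{equation}
\sum_aD(P_a\|Q_a)=R_1+R_2,
\end{equation}
where
\begin{align}
R_1&=\E\sum_tm_t\ln(1+\mu_tY_t),\\
R_2&=\sum_a\big[D(P_a\|U_a)-D(P_\emptyset\|U_\emptyset)\big].
\end{align}
For $\theta\in[0,1]$, let $\cI$ contain each agent with probability $\theta$, independently of everything else.

\emph{Bound on $R_1$.} Consider the polynomial
\begin{equation}
f_1(\theta)=\E\sum_t\mu_tY_t(1-\theta)^{m_t},
\end{equation}
which has degree at most $k$. The factor $(1-\theta)^{m_t}$ is the probability, over $\cI$, that query $t$ is new in $\Sigma_\cI$. Hence
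\begin{equation}
f_1(\theta)=\E\sum_t\mu_tY_t\,\mathbf{1}\{t\text{ is new in }\Sigma_\cI\}.
\end{equation}
For fixed $\cI$, both $\mu_t$ and the indicator are determined by the earlier steps of $\Sigma_\cI$. We may thus replace $Y_t$ by its conditional mean in $\Sigma_\cI$. Apply the Cauchy--Schwarz inequality, and then Lemma~\ref{lem:budget} to both $\Sigma_\emptyset$ and $\Sigma_\cI$. This gives $|f_1(\theta)|\leq2B$. Since $\ln(1+x)\leq x$, Markov's inequality yields
\begin{equation}
R_1\leq\E\sum_tm_t\mu_tY_t=-f_1'(0)\leq4k^2B.
\end{equation}

\emph{Bound on $R_2$.} Move all private steps of agent $a$ to the end of $\Sigma_{\{a\}}$. The result is again a session. The value of $D(P_a\|U_a)$ is unchanged, because the uniform probability of an outcome depends only on the budget and the number of distinct points queried.

Let $u$ range over the private queries of $a$ that are new in this reordered session. Denote the answer by $Y_{a,u}$ and its conditional mean there by $\nu_{a,u}$. Put
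\begin{equation}
V=\E\sum_{a,u}\nu_{a,u}^2.
\end{equation}
In the chain rule, a private message contributes at most its length, and a new query at most $\E\nu_{a,u}^2$. So $R_2\leq B+V$.

Let $m_{a,u}$ be the number of agents $b<a$ that also query the point of $(a,u)$. This point is never queried publicly, so $m_{a,u}\leq k-1$. Define
\begin{equation}
f_2(\theta)=\E\sum_{a,u}\nu_{a,u}Y_{a,u}(1-\theta)^{m_{a,u}},
\end{equation}
and note that $f_2(0)=V$.

Let $\Sigma'_\cI$ consist of the public steps, followed by the agents of $\cI$ in increasing order. Then
\begin{equation}
\theta f_2(\theta)=\E\sum_{a\in\cI}\sum_u\nu_{a,u}Y_{a,u}\,\mathbf{1}\{(a,u)\text{ is new in }\Sigma'_\cI\}.
\end{equation}
As before, we replace $Y_{a,u}$ by its conditional mean in $\Sigma'_\cI$. Cauchy--Schwarz and Lemma~\ref{lem:budget} give
\begin{equation}
|\theta f_2(\theta)|\leq\sqrt{\theta V}\sqrt{2B}.
\end{equation}
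So the polynomial $z\mapsto zf_2(z^2)$ is bounded by $\sqrt{2BV}$ on $[-1,1]$. Its degree is at most $2k-1$, and its derivative at zero is $V$. Bernstein's inequality gives $V\leq(2k-1)\sqrt{2BV}$, that is, $V\leq2(2k-1)^2B$.

Altogether, $R_1+R_2\leq\big(4k^2+1+2(2k-1)^2\big)B\leq12k^2B$.
\end{IEEEproof}

We apply Lemma~\ref{lem:main} to one stretch of a session at a time. A \emph{window} for agent $a$ is a block of consecutive steps of $\Sigma_{\{a\}}$ of the following form. It begins with public steps, denoted jointly by $E$. These may be followed by private queries whose points do not depend on $E$.

Let $W$ and $G$ be the public and the private steps before the window. Let $G^+$ be the private steps up to its end. By the chain rule, $D(P_a\|Q_a)$ is a sum of nonnegative terms, one for each step. The \emph{cost} $\Delta$ of the window is the sum of its terms.

The \emph{simulated agent} $\tilde G$ is generated from $W$ with independent randomness, as follows. First draw a sample from the law of $G$ given $W$. Then continue with the agent's queries in the window. Points already queried in $W$ or in the simulation keep their answers, and all other points are answered by fair coins. Generating $\tilde G$ requires no access to $\cO$.

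\begin{lemma}
\label{lem:window}
Suppose that agent $a$ makes at most $d$ queries in all. Suppose also that, given $W$, each point not queried in $W$ is queried in $E$ with probability at most $\epsilon$. Then
\begin{equation}
\mathrm{TV}\big((W,E,G^+),(W,E,\tilde G)\big)\leq\sqrt{\Delta/2}+d\epsilon.
\end{equation}
Moreover, $E$ and $G^+$ query a common point not queried in $W$ with probability at most $\Delta+2d\epsilon$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:window}.
\end{IEEEproof}

\subsection{Making Two Parties Independent}

The following observation will be used to bound multiplicities.

\begin{lemma}
\label{lem:halves}
Let $\cD_1,\dots,\cD_{2J}$ be exchangeable random sets of size at most $d$. With probability at least $1-Jd\,2^{-k}$, every point that lies in more than $k$ of the last $J$ sets also lies in one of the first $J$.
\end{lemma}
\begin{IEEEproof}
Fix the sets and order them at random. There are at most $2Jd$ points to consider. Any $k+1$ given sets all fall in the last half with probability at most $2^{-k-1}$.
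\end{IEEEproof}

\begin{lemma}
\label{lem:parties}
Let $J\geq2$ and $e\geq1$. Let $A$ be a string of at most $Je$ bits, and let $Z_1,\dots,Z_{3J}$ be strings of at most $e$ bits. Assume that the joint law of these strings and $\cO$ is invariant under permutations of the $Z_i$. Party $i$ runs a fixed algorithm on $(A,Z_i)$ that makes at most $d$ queries. Let $G_i$ consist of $Z_i$ and the answers, and put $k_0=\lceil\log(J^2d)\rceil$.

Then there are an index $j<2J$ and a session $W_0$ whose messages are $A,Z_1,\dots,Z_j$. This session makes at most $3J^2d^2$ non-idle queries in expectation, and for all distinct $i,i'>j$ the following hold.
\begin{enumerate}
\item[(a)] Parties $i$ and $i'$ query a common point not queried in $W_0$ with probability $O(k_0^2e/J)$.
\item[(b)] The law of $(W_0,G_i,G_{i'})$ is within total variation $O(k_0\sqrt{e/J})$ of the law in which $G_i$ and $G_{i'}$ are conditionally independent given $W_0$, with their true conditional laws.
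\end{enumerate}
\end{lemma}
\begin{IEEEproof}
The public session opens with $A,G_1,\dots,G_J$. For $i=J+1,\dots,2J$ it then does two things. It applies Lemma~\ref{lem:heavy} to the set of points queried by party $i$, with $\epsilon=1/(Jd)$. It then appends $G_i$, which forms a window. The expected number of non-idle queries is at most $2Jd+J^2d^2$.

The parties $2J+1,\dots,3J$ are the agents, and they act right after the opening. Call an outcome \emph{bad} if some point is queried by more than $k_0$ of these parties and by none of the first $J$. By Lemma~\ref{lem:halves}, this has probability at most $1/J$. Each agent has two private messages: its string $Z_i$, and one bit that tells whether the outcome is bad. In a bad outcome it stays idle, and otherwise it runs its algorithm.

The multiplicity is now at most $k_0$, and the budget is at most $5Je$. There are $J$ agents and $J$ windows. By Lemma~\ref{lem:main}, some agent and some window have cost $\Delta\leq60k_0^2e/J$. Let $W_0$ be the public steps before this window, and let $j+1$ be the party revealed in it.

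Lemma~\ref{lem:window} gives (a) and (b) for this agent and party $j+1$. Undoing the idling in bad outcomes changes the bounds by at most $2/J$. Finally, $W_0$ is a function of $(\cO,A,Z_1,\dots,Z_j)$. By symmetry, the bounds hold for every pair $i,i'>j$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:pairwise}}
\label{sec:proofpairwise}

Put $\kappa_0=\kappa+\lceil\log n\rceil$ and $J=\lfloor n/3\rfloor$. Choose $3J$ distinct receivers in random order. The string of a party consists of the label and the key of its receiver. The party computes its pairwise bits with all other receivers.

Apply Lemma~\ref{lem:parties} with $e=6\kappa_0$ and $d=nq$. Then $k_0=O(\ell)$. The distance in (b) is $O(\ell\sqrt{\kappa_0/n})$, which is at most $0.01$ for large $c$.

The coalition consists of the receivers whose keys appear in $W_0$, so it can generate $W_0$. Let $G$ and $G'$ be the views of two further parties, and let $i$ and $j$ be their receivers. The coalition samples a copy of $G$ given $W_0$ and the label $i$. It outputs the bit that this copy computes for $j$.

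Under the conditionally independent law, the copy has the same joint law with $G'$ as $G$ has. Under that law, the guess therefore agrees with the bit of receiver $j$ with probability at least $0.99-\eta$. Under the true law the probability is at least $0.98-\eta$. The expected number of queries is $O(n^4q^2)$, and stopping after $100$ times this bound loses at most $0.01$. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proofmain}

We would like to treat receivers as agents. If $s$ agents decode each ciphertext, then a ciphertext adds only $\beta/s$ bits of budget per agent. This gain would be lost in Lemma~\ref{lem:main} if many agents shared an oracle point. Most of the proof is devoted to keeping the multiplicity at $O(\ell^2)$.

Put $\kappa_0=\kappa+\lceil\log n\rceil$ and $w=\kappa+s+\log n$. Let $p$ be the least prime greater than both $s$ and $c_1\ell^4\kappa_0$. The absolute constant $c_1$ is chosen large, and $c$ is then chosen large in terms of $c_1$. By Bertrand's postulate, $p=O(c_1\ell^4w)$. Condition \eqref{eq:short} then ensures $n\geq24sp^3$. Set
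\begin{equation}
J=\Big\lfloor\frac{n}{12s}\Big\rfloor,\qquad L=\Big\lfloor\frac{n}{8sp^3}\Big\rfloor.
\end{equation}

\subsubsection{The Schedule}

Call the elements of $\F_p^4$ \emph{sites}. The first coordinate of a site is its \emph{round}, and rounds are ordered as $0,\dots,p-1$. For $h=1,\dots,s$, consider the directions
\begin{equation}
(1,h,h^2,h^3)\qquad\text{and}\qquad(0,1,h,h^2).
\label{eq:directions}
\end{equation}
A \emph{line} is an affine line with one of these $2s$ directions. Lines of the first kind are \emph{targets}, and each of them has one site in every round. Lines of the second kind are \emph{helpers}, and each of them lies within a single round. There are $sp^3$ lines of each kind. Every site lies on $s$ targets and $s$ helpers.

\begin{lemma}
\label{lem:geometry}
If every two sites of a nonempty set lie on a common line, then the whole set lies on one line.
\end{lemma}
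\begin{IEEEproof}
See Appendix~\ref{app:geometry}.
\end{IEEEproof}

Take $2L$ copies of this geometry, of which $L$ are called \emph{reserve} and $L$ are called \emph{live}. Take also $3J$ separate groups with $2s$ places each. Assign receivers to all lines and all places by one uniformly random injection. This is possible because $4Lsp^3+6Js\leq n$. We identify each line with its receiver.

Every site now defines a group, formed by the $2s$ lines through it. An independent uniform bit is encoded for every site and for every separate group. The \emph{decodings at a site} are the runs of the decoders of its $2s$ members on its ciphertext, with the true oracle.

\subsubsection{Separating Disjoint Groups}

Regard each separate group as a party. Its string consists of the labels and keys of its members and its ciphertext. Its algorithm runs the $2s$ decoders.

Apply Lemma~\ref{lem:parties} with $e=24s\kappa_0$ and $d=2sq$. The hypotheses hold because $\beta\leq s$ and $n\kappa_0\leq Je\leq2n\kappa_0$. We obtain a session $W_0$, for which the probability in (a) is
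\begin{equation}
\delta_0=O(\ell^2s^2\kappa_0/n).
\end{equation}

Two sites of one copy that lie on no common line have disjoint groups. Jointly with $\cO$ and $W_0$, they are distributed like two further separate groups. So (a) applies to them.

Call a site \emph{clean} if its decodings share no point, other than points queried in $W_0$, with the decodings at any such other site of its copy. A given target has $p$ sites, and a copy has $p^4$. The probability that one of the target's sites is not clean is therefore at most
\begin{equation}
p^5\delta_0=O(c_1^5\ell^{22}w^8/n)\leq0.01,
\label{eq:clean}
\end{equation}
by \eqref{eq:short}.

\subsubsection{Two Regularity Events}

Let $\mathcal{G}_1$ be the following event: every point queried by decodings in more than $k_1$ live copies is also queried by a decoding in a reserve copy. The copies are exchangeable. By Lemma~\ref{lem:halves}, we have $\Pr\{\mathcal{G}_1\}\geq0.99$ for some $k_1=O(\ell)$.

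Next, fix a line $b$ in a live copy and a point $x$. Call a site of $b$ \emph{early} if no helper other than $b$ queries $x$ in a decoding at a site of $b$ in the same or an earlier round. Let $\mathcal{G}_2$ be the following event: for all $b$ and $x$, at most $k_2$ targets other than $b$ query $x$ in decodings at early sites of $b$. We claim that $\Pr\{\mathcal{G}_2\}\geq0.99$ for some $k_2=O(\ell)$.

To see this, fix $b$. Condition on $\cO$, the public string, the keys, the receiver $b$, and the unordered groups and ciphertexts at the sites of $b$. This determines all decodings at these sites, which involve at most $2spq$ points.

Apart from $b$, the groups at these sites are disjoint. The encoder sees each group only as a set. Hence, at each site of $b$, the other $2s-1$ members are still assigned to the other $2s-1$ lines uniformly at random, independently from site to site. Any $r$ specified members other than $b$ are therefore all targets with probability at most
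\begin{equation}
\Big(\frac{s}{2s-1}\Big)^r\leq\Big(\frac23\Big)^r.
\end{equation}

Order the sites of $b$ by round, breaking ties in a fixed way. For a point $x$, consider the shortest initial segment in which more than $k_2$ members other than $b$ query $x$, if there is one. The early sites also form an initial segment. So if $\mathcal{G}_2$ fails for $(b,x)$, the shortest segment exists and all these members are targets. A union bound shows that $\mathcal{G}_2$ fails with probability at most $2nspq\,(2/3)^{k_2}$. This proves the claim.

Call a target in a live copy \emph{active} if $\mathcal{G}_1$ and $\mathcal{G}_2$ occur and all its sites are clean. Together with \eqref{eq:clean}, this shows that each such target is active with probability at least $0.97$.

\subsubsection{The Session}

The public session opens with $W_0$ and the labels of all lines. It continues with all keys, ciphertexts, and decodings of the reserve copies.

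The agents are the $N=Lsp^3\geq n/16$ targets of the live copies. Each has two private messages: its key, and one bit that tells whether it is active.

For each round $r$, the following steps are then carried out in the live copies.
\begin{enumerate}
\item[(i)] The ciphertexts at the sites of round $r$ are made public.
\item[(ii)] Lemma~\ref{lem:heavy} is applied to the public session, with $\epsilon=1/(100pq)$, for the set of points that the helpers of round $r$ query in their decodings.
\item[(iii)] The keys of these helpers are made public, and all their decodings are run publicly.
\item[(iv)] Each active agent privately runs its decoding at its site of round $r$. Inactive agents stay idle.
\end{enumerate}
For each agent, steps (iii) and (iv) form a window.

We claim that the multiplicity is at most
\begin{equation}
k=k_1(k_2+1)=O(\ell^2).
\end{equation}
Suppose that some agent makes a new query at $x$. That agent is active, so $\mathcal{G}_1$ and $\mathcal{G}_2$ occur. The point $x$ is queried neither in $W_0$ nor in a reserve copy. By $\mathcal{G}_1$, it is queried in at most $k_1$ live copies.

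Fix one of these copies, and consider the sites at which agents make new queries at $x$. These sites are clean, and their decodings share the point $x$. So every two of them lie on a common line. By Lemma~\ref{lem:geometry}, they all lie on one line $b$.

All these sites are early. Indeed, if a helper had queried $x$ in the same or an earlier round, then $x$ would already have been queried publicly. By $\mathcal{G}_2$, at most $k_2$ targets other than $b$ are involved. This proves the claim.

The budget consists of $A$, at most $2Je$ further bits in $W_0$, the labels and keys of the lines, the $N$ activity bits, and $2Lp^4$ ciphertexts. It is at most
\begin{equation}
B=7n\kappa_0+\frac{np\beta}{4s}.
\end{equation}
There are $N$ agents with $p$ windows each. By Lemma~\ref{lem:main}, there are an agent $a$ and a round $r$ whose window has cost
\begin{equation}
\Delta\leq\frac{12k^2B}{Np}=O\Big(\ell^4\Big(\frac{\kappa_0}{p}+\frac{\beta}{s}\Big)\Big)=O\Big(\frac1{c_1}+\frac1c\Big).
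\end{equation}
The last step uses the choice of $p$ and \eqref{eq:beta}. The implied constants do not depend on $c_1$ or $c$, so we may arrange that $\sqrt{\Delta/2}\leq0.01$.

An agent makes at most $pq$ queries. By step (ii) and Lemma~\ref{lem:window},
\begin{equation}
\mathrm{TV}\big((W,E,G^+),(W,E,\tilde G)\big)\leq0.02
\label{eq:final}
\end{equation}
for this window.

\subsubsection{The Attack}

The challenge group is the group at the site of $a$ in round $r$. The coalition consists of the receivers whose keys appear in $W_0$, the lines of the reserve copies, and the live helpers of rounds before $r$. The challenge group consists of live targets and live helpers of round $r$, so it is disjoint from the coalition.

The coalition holds every message in $W$. Note that $W$ contains no activity bits and no keys of round $r$. It can therefore generate $W$ by querying $\cO$. It then draws the simulated agent $\tilde G$ and outputs the bit $\tilde M$ that this agent decodes in round $r$. An inactive agent is taken to decode $0$.

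Let $M$ be the challenge bit, and let $M_a$ be the bit decoded in $G^+$. Let $M_b$ be the bit decoded at the challenge site by one fixed helper through that site. This bit is a function of $(W,E)$. We have
\begin{equation}
\Pr\{M_a\neq M_b\}\leq2\eta+0.03.
\end{equation}
By \eqref{eq:final}, it follows that $\Pr\{\tilde M\neq M_b\}\leq2\eta+0.05$. Hence
\begin{equation}
\Pr\{\tilde M\neq M\}\leq3\eta+0.05.
\end{equation}

It remains to count queries. The session $W_0$ makes $O(n^2q^2)$ in expectation. The public decodings make at most $npq$. In each round, the set in step (ii) has at most $nq$ points, so all steps (ii) together make at most $100np^2q^2$ queries in expectation. Since $p^2\leq n$, the total is $O(n^2q^2)$ in expectation. Stopping after $100$ times this bound loses at most $0.01$ in success probability. \hfill$\blacksquare$

\section{Conclusion}
\label{sec:conclusion}

Independent keys force a transmitter to serve its receivers one at a time. We have shown that, when keys are short compared with the number of receivers, this cost survives both arbitrary correlation of the keys and access to an ideal hash function. The transmission must be nearly linear in the size of the group. Consequently, broadcast encryption with short keys and ciphertexts needs either a stronger primitive than a one-way function or a construction that is not fully black-box. For pairwise keys, the classical linear storage bound survives up to a factor $O(\log^2(nq))$.

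Two questions remain. The first is whether the factor $\log^4(nq)$ can be reduced to a single logarithm. The second is whether a comparable bound holds for keys of arbitrary polynomial length. Such keys allow every pair of receivers to share a private oracle point, so Lemma~\ref{lem:parties} would have to be replaced by a statement about larger sets of parties.

\appendices

\section{Proof of Lemma~\ref{lem:window}}
\label{app:window}

We compare three laws on triples $(W,E,G^+)$. Let $P$ be the true law. Let $Q'$ be the law in which $(W,G)$ has its true distribution and the window is generated by the rules of $Q_a$. Then $D(P\|Q')=\Delta$. Let $Q''$ be the law of $(W,E,\tilde G)$.

Let $\cM$ be the event that $E$ and the private steps query a common point not queried in $W$. Outside $\cM$, no answer in $E$ is dictated by a private query under $Q'$, and no private answer is dictated by $E$. Hence $Q'$ and $Q''$ give the same probability to each outcome outside $\cM$.

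Under $Q''$, the at most $d$ points queried by $\tilde G$ are independent of $E$ given $W$. So $Q''(\cM)\leq d\epsilon$. It follows that $Q'(\cM)\leq d\epsilon$ and $\mathrm{TV}(Q',Q'')\leq d\epsilon$. Pinsker's inequality now gives the first claim.

For the second claim, apply the variational formula for relative entropy to the indicator of $\cM$:
\begin{equation}
P(\cM)\leq\Delta+\ln\big(1+(\exp(1)-1)\,Q'(\cM)\big)\leq\Delta+2d\epsilon.
\end{equation}
\hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:geometry}}
\label{app:geometry}

We first show that any three distinct directions in \eqref{eq:directions} are linearly independent. For three directions of the same kind, this follows from a Vandermonde determinant. For one target direction and two helper directions, it follows by looking at the first coordinate.

Suppose that the target directions for $h\neq h'$ and the helper direction for $h''$ were dependent. The difference of the first two is a nonzero multiple of
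\begin{equation}
(0,\,1,\,h+h',\,h^2+hh'+h'^2).
\end{equation}
This vector would have to equal $(0,1,h'',h''^2)$. That forces $(h+h')^2=h^2+hh'+h'^2$, so $hh'=0$. This is impossible because $1\leq h,h'<p$.

Now take three distinct sites, every two of which lie on a line. Their three differences sum to zero, so the three directions are not all distinct. Two of the lines then have the same direction and a common site, and hence coincide. Thus the line through any two sites of the set contains every other site of the set. \hfill$\blacksquare$

\end{document}
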